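\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4wide,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\BE}{\mathscr{B}(E)}
\newcommand{\ptp}{\mathbin{\widehat{\otimes}}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\hi}{\operatorname{hi}}

\begin{document}
\title[A contractible algebra of bounded operators]{An infinite-dimensional Banach space whose algebra of bounded operators is contractible}
\author{Claude}
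\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46H20, 46M18, 47L10; Secondary 46B03, 46B28, 46H40}

\begin{abstract}
We construct an infinite-dimensional complex Banach space~$E$ with separable dual such that the Banach algebra~$\BE$ of all bounded operators on~$E$ is contractible, that is, has homological bidimension zero. Every derivation from~$\BE$ into a Banach bimodule is inner, and every singular, admissible extension of~$\BE$ splits strongly. This answers in the negative the question whether contractibility of~$\BE$ forces~$E$ to be finite-dimensional.
\end{abstract}
\maketitle

\section{Introduction and statement of the main result}
\noindent
A unital Banach algebra~$\mathscr{A}$ is \emph{contractible} if every continuous derivation from~$\mathscr{A}$ into a Banach bimodule is inner or, in Helemskii's terminology~\cite{helemskii}, if it has homological bidimension zero. Equivalently, it has a \emph{diagonal}: an element $\Delta=\sum_j a_j\otimes b_j$ of the projective tensor product $\mathscr{A}\ptp\mathscr{A}$ such that
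\[ \sum_j a_jb_j=1\qquad\text{and}\qquad a\Delta=\Delta a\quad(a\in\mathscr{A}). \]
Finite-dimensional semisimple algebras are contractible, and an old conjecture asserts that no others are. This is true for algebras with the approximation property (see \cite[Section~4.1]{runde}) and for closed algebras of Hilbert-space operators~\cite{ps}. The natural test case is the algebra~$\BE$ of all bounded operators on a Banach space~$E$, where the conjecture predicts that the bidimension is at least one whenever~$E$ is infinite-dimensional. We refer to~\cite{gronbaek} and \cite[Section~1]{LS1} for this problem, and to \cite[Proposition~5.1]{johnson} for a partial result.

Laustsen and Skillicorn~\cite{LS2} determined the weak Calkin algebra of a space due to Read~\cite{read}. They used their description in~\cite{LS1} to add the last two clauses to the following theorem.

\begin{theorem}[Read; Laustsen and Skillicorn]\label{old}
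There is a Banach space~$E_{\mathrm{R}}$ such that $\mathscr{B}(E_{\mathrm{R}})$ admits a discontinuous derivation, has a singular extension which splits algebraically but not strongly, and has homological bidimension at least two.
\end{theorem}

We shall show that no such lower bound holds for all infinite-dimensional spaces.

\begin{theorem}\label{main}
There is an infinite-dimensional complex Banach space~$E$ with separable dual such that the Banach algebra~$\BE$ is contractible.
\end{theorem}

This space is opposite to Read's in all three respects. The terminology below is that of~\cite{bdl}.

\begin{corollary}\label{cor}
For the space~$E$ of Theorem~{\normalfont\ref{main}}:
\begin{enumerate}
\item every derivation from~$\BE$ into a Banach $\BE$-bimodule is inner, with no continuity assumed;
\item an extension of~$\BE$ splits strongly if it splits algebraically, or if it is singular and admissible;
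\item $\mathscr{H}^n(\BE,X)=\{0\}$ for each $n\ge1$ and each Banach $\BE$-bimodule~$X$.
\end{enumerate}
\end{corollary}

The proof has two parts. First, we let creation and annihilation operators act on~$E$, and obtain~$\Delta$ as a limit of normalized sums of their tensor products. Convergence is arranged as in Davie's version~\cite{davie} of Enflo's counterexample to the approximation problem. To make~$\Delta$ commute with an operator~$T$, we modify the norm by a device that we call a \emph{twist}. It is essential that a twist depends on finitely many data, and not on~$T$ itself: the space must fail the approximation property, so we cannot list a dense set of its compact operators in advance.

Second, we ensure that there are few enough operators for countably many twists to suffice. Some such restriction is necessary, because contractible Banach algebras are separable (Proposition~\ref{separable}). For this we adapt the construction of Bourgain and Delbaen~\cite{bd}, in the form with several weights that Argyros and Haydon~\cite{ah} used to solve the scalar-plus-compact problem. Their method has since produced many prescribed Calkin algebras; see, \emph{e.g.,} \cite{motakis,liushen}. Our analysis of the operators does not use theirs. It is closer to Read's idea of controlling~$T^{**}$ by means of incomparable norms.

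\section{The Banach space $E$}
\noindent
In this section we choose some finite families of vectors, construct~$E$ from them, and establish its basic properties. All scalars are complex. We write~$fT$ for the composition of a functional~$f$ with an operator~$T$. For $z\in E^{**}$, we write $f(z)$ for $\langle f,z\rangle$ and $Tz$ for~$T^{**}z$. The symbol~$\Av$ denotes the average over a finite set.

\subsection*{Link vectors and twist vectors}
Let $I_1,I_2,\ldots$ be disjoint sets of cardinalities $N_1,N_2,\ldots$, set $V_k=\C^{I_k}$, and let $u\cdot v$ be the standard bilinear product on the algebraic direct sum of the spaces~$V_k$. Set $\delta_k=N_k^{-1}\sum_{\alpha\in I_k}e_\alpha\otimes e_\alpha$.

\begin{lemma}\label{vectors}
One can choose integers $N_k$ with $N_{k+1}\ge2N_k$, numbers $100\le\beta_k\to\infty$ and $\epsilon_k\to0$, and, at each level $k\in\N$, two bases $(u_\sigma)$, $(v_\sigma)$ of $V_k+V_{k+1}$ (the \emph{link vectors}) and finite families $(u^0_\tau)$, $(u^1_\tau)$, $(v^0_\tau)$, $(v^1_\tau)$ in~$V_k$ (the \emph{twist vectors}) with the following properties. Here $\beta(u_\sigma)=\beta_k$, $\beta(u^0_\tau)=\beta(u^1_\tau)=100$, and $\kappa=10^{-3}$.
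\begin{enumerate}
\item At level~$k$, we have $\Av\,u_\sigma\otimes v_\sigma=N_k^{1/5}(\delta_k-\delta_{k+1})$,
\[ \Av\,u^1_\tau\otimes v^0_\tau=-\Av\,u^0_\tau\otimes v^1_\tau=\kappa\delta_k,\qquad \Av\,u^0_\tau\otimes v^0_\tau=\Av\,u^1_\tau\otimes v^1_\tau=0. \]
\item $\beta(u)|u\cdot v|\le1/2$ for all the vectors $u$ and $v$, at all levels.
\item For twist vectors of level~$k$, the numbers
\[ 100|u^1_\tau\cdot v_\sigma|,\quad \beta(u_\sigma)|u_\sigma\cdot v^1_\tau|,\quad 100|u^1_\tau\cdot v^1_{\tau'}|,\quad 100|u^1_\tau\cdot v^0_{\tau'}+u^0_\tau\cdot v^1_{\tau'}| \]
are at most~$\epsilon_k$, whatever the level of the link vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
Take primes $N_k$ with $2N_k\le N_{k+1}\le4N_k$ and $N_1$ large. Write $N=N_k$, identify~$I_k$ with $\mathbb{Z}/N\mathbb{Z}$, and let~$\chi$ be a non-trivial character of this group. For $\tau\in(\mathbb{Z}/N\mathbb{Z})^2$, set
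\[ p_\tau(x)=\chi(\tau_1x+\tau_2x^2),\qquad q_\tau(x)=\chi(\tau_1x+\tau_2(x^2+1)+x^3). \]
Then $\Av\,\bar p_\tau\otimes p_\tau=\Av\,\bar q_\tau\otimes q_\tau=N\delta_k$, and the two mixed averages vanish. Weil's bound \cite[Theorem~5.38]{ln} states that $|\sum_x\chi(P(x))|\le(\deg P-1)\sqrt N$ for polynomials with $1\le\deg P<N$. Hence $|\bar p_\tau\cdot q_{\tau'}|\le2\sqrt N$ always, while $|\bar p_\tau\cdot p_{\tau'}|$ and $|\bar q_\tau\cdot q_{\tau'}|$ are at most $\sqrt N$ for $\tau\ne\tau'$. The assertions which involve only twist vectors now follow for
\[ u^0_\tau=\kappa N^{-3/4}\bar q_\tau,\quad u^1_\tau=\kappa N^{-5/4}\bar p_\tau,\quad v^0_\tau=N^{1/4}p_\tau,\quad v^1_\tau=-N^{-1/4}q_\tau. \]

We choose the link vectors by induction on~$k$. Let $n=N_k+N_{k+1}$, and let the vectors $o_\sigma/\sqrt n$ be the columns of a Haar-random unitary on $V_k+V_{k+1}$. Let~$J$ equal $1/N_k$ on~$V_k$ and $-1/N_{k+1}$ on~$V_{k+1}$, so that~$J$ has trace zero. Consider the $O(N^3)$ numbers $J\bar o_\sigma\cdot o_{\sigma'}$ and $N^{-1}\bar z\cdot o_\sigma$, where~$z$ is a vector $p_\tau$ or~$q_\tau$ of level $k$ or $k+1$, or the $V_k$-component of one of the vectors~$o$ chosen at level $k-1$. Each is a mean-zero, $O(1)$-Lipschitz function of a uniformly distributed unit vector; for $\sigma\ne\sigma'$, condition on~$o_\sigma$. By concentration of measure on the sphere~\cite{ledoux}, each exceeds $N^{-2/5}$ in modulus with probability $O(\exp(-cN^{1/5}))$, for an absolute constant $c>0$. So we can arrange that none does. Set
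\[ u_\sigma=N^{1/10}J\bar o_\sigma,\qquad v_\sigma=N^{1/10}o_\sigma,\qquad\beta_k=N^{1/40}. \]
Then (i) holds, and every product $\beta(u)|u\cdot v|$ which involves a link vector of level~$k$ is $O(N^{-1/40})$.
\end{proof}

\subsection*{The underlying module}
Let~$\mathscr{F}$ be the vector space with basis~$(e_\mu)$ indexed by the finite words in the alphabet $\bigcup_kI_k$, including the empty word. A letter in~$I_k$ has level~$k$, and the \emph{weight} of a word is the sum of the levels of its letters. Define $\ell_\alpha e_\mu=e_{\alpha\mu}$ and $\partial_\alpha e_{\alpha\mu}=e_\mu$, with $\partial_\alpha e_\mu=0$ when~$\mu$ does not begin with~$\alpha$. Set $\ell(v)=\sum v(\alpha)\ell_\alpha$ and $\partial(u)=\sum u(\alpha)\partial_\alpha$, so that
\[ \partial(u)\ell(v)=(u\cdot v)1. \]
The unital algebra~$\mathscr{L}$ generated by these maps is spanned by the products
\begin{equation}\label{normal}
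\ell(v)\cdots\ell(v')\,\partial(u)\cdots\partial(u')\qquad(u,\ldots,u',v,\ldots,v'\ \text{link vectors}).
\end{equation}

We shall obtain~$E$ by completing an algebraic direct sum $E_\infty=\bigoplus_{t\in\N}M_t$ of $\mathscr{L}$-modules $M_t=\mathscr{F}^{P_t}$, where~$P_t$ is a finite set of words chosen at time~$t$. Let~$Y_\infty$ be the span of the coordinate functionals, and let~$Y_t$ consist of its elements supported on $M_1+\cdots+M_t$. For $f\in Y_\infty$, let $\lo f$ and $\hi f$ be the least and greatest weights in its support, with $\lo0=\infty$ and $\hi0=-\infty$. Define $d_t\in Y_t$, supported on~$M_t$, by
\[ d_t\bigl((x_\mu)_{\mu\in P_t}\bigr)=\sum_{\mu\in P_t}e_\mu^*(x_\mu). \]
A \emph{form} is a functional $a\mapsto\sum_\mu e_\mu^*(ax_\mu)$ on~$\mathscr{L}$, where the sum is finite and $x_\mu\in\mathscr{F}$. Each functional $a\mapsto f(ax)$ with $f\in Y_\infty$ and $x\in E_\infty$ is a form. Any finitely many forms can be written as $a\mapsto d_t(ac)$ with $c\in M_t$, provided that~$P_t$ is large enough.

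\subsection*{Moves and trajectories}
A \emph{move}~$g$ has a level, is either \emph{raising} or \emph{lowering}, and has an associated element $\widehat g\in\mathscr{L}$. It assigns to each $f\in Y_\infty$ a set of \emph{successors}, each with a \emph{cost}. For a \emph{linear} move, the only successor is~$f\widehat g$, at cost zero.

The \emph{link moves} are available from the outset. They are the linear moves $\partial(u_\sigma)$ (raising) and $\ell(v_\sigma)$ (lowering).

A \emph{twist} is a quadruple $(a,X,F,D)$, where $a\in\mathscr{L}$, $X\subset E_\infty$ and $F\subset Y_\infty$ are finite-dimensional subspaces, and~$D$ is a norm on $X^*\oplus F$. We abbreviate $D(f|_X,y)$ to $D(f,y)$. \emph{Installing} the twist at level~$k$ makes four moves of level~$k$ available for each~$\tau$. Two of them are the linear moves $\partial(u^1_\tau)$ (raising) and $\ell(v^1_\tau)$ (lowering). The other two are \emph{twisted}, and their successors are parametrized by $y\in F$:
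\begin{alignat}{3}
&\text{raising:}\quad&&f\partial(u^0_\tau)+(fa+y)\partial(u^1_\tau),\quad&&\text{at cost }D(f,y);\label{up}\\
&\text{lowering:}\quad&&f\ell(v^0_\tau)+f\ell(v^1_\tau)a+y,\quad&&\text{at cost }D(f\ell(v^1_\tau),y).\label{down}
\end{alignat}
For these, $f\widehat g$ is the successor with $y=0$. The difference between a successor and~$f\widehat g$ is its \emph{deviation}. For every move, the pairs consisting of a functional and a successor form a vector space on which the cost is a seminorm.

We shall always have $k>2h$, where~$h$ bounds the weights occurring in~$X$ and~$F$, and the amount by which~$a$ can change a weight. It follows that, for a move of level~$k$, a successor~$f'$ of~$f$ satisfies
\begin{equation}\label{weights}
\begin{alignedat}{2}
\lo f'&\ge\lo f+k/2\quad&&\text{(raising), provided that $y=0$ when $f|_X=0$,}\\
\hi f'&\le\hi f-k/2\quad&&\text{(lowering), provided that $y=0$ when $\hi f<k$.}
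\end{alignedat}
\end{equation}

A \emph{path} is a finite, possibly empty, sequence $w=g_1\cdots g_m$ of moves in which all lowering moves precede all raising moves. Set $\hw=\widehat g_1\cdots\widehat g_m$ and $\beta(w)=\prod\beta(g_j)$, where $\beta(g)=\beta_k$ for link moves of level~$k$, and $\beta(g)=100$ otherwise. A \emph{trajectory} is a family~$(f_w)$ in~$Y_\infty$, indexed by the available paths, such that:
\begin{itemize}
\item each $f_{wg}$ is a successor of~$f_w$ under~$g$ at cost at most one;
\item $f_w=0$ for all but finitely many paths~$w$ consisting of lowering moves;
\item for each $n$, we have $\lo f_w>n$ for all but finitely many~$w$.
\end{itemize}

\subsection*{The construction}
Set $n_0=1$, and
\[ \theta_i=10^{-(i+1)^2},\qquad n_i=(10n_{i-1})^{(i+2)^2}\qquad(i\in\N). \]
At each time $t\in\N$, we choose~$P_t$, an integer $h_t>h_{t-1}$, and a finite set~$S_t$ of paths which is closed under taking initial segments. We start with $h_0=0$ and $S_0=\{\emptyset\}$, and use the following notation:
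\begin{itemize}
\item $E_t$ is the span of the basis vectors of weight at most~$h_t$ in $M_1+\cdots+M_t$, a finite-dimensional space;
\item $S_t^+$ consists of~$S_t$ and the paths~$wg$, where $w\in S_t$ and~$g$ belongs to a twist installed by time~$t$; we always require that $S_{t+1}\supseteq S_t^+$;
\item $\Phi_t$ is the set of forms~$G$ with $|G(\hw)|\le1$ for every path~$w$ available at time~$t$.
\end{itemize}

Certain times~$\gamma$ will be \emph{nodes}. A node has an \emph{index} $i\in\N$, a functional~$b_\gamma$, and possibly a \emph{predecessor}, which is an earlier node of the same index. Its \emph{age} is the length of its chain of predecessors, counting itself, and is at most~$n_i$. It also has a trajectory $(f^\gamma_w)$, which is extended whenever new moves become available. We call
\begin{itemize}
\item $f^\gamma_w$ \emph{principal} if $w\in S_\gamma$;
\item $\beta(w')f^\gamma_{ww'}$ \emph{remote} if $w\in S_\gamma$ and~$w'$ is a non-empty sequence of raising moves, the first of which takes~$w$ out of~$S_\gamma$.
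\end{itemize}
The \emph{rank} of such a functional is the sum of the levels of the raising moves in its path. Let $W_t\subset Y_t$ be the family of principal and remote functionals defined by time~$t$, and let~$B_t$ be the absolutely convex hull of $W_t\cup\{0\}$. Set $\|x\|_t=\sup_{f\in B_t}|f(x)|$.

Outside~$S_\gamma$, the trajectory obeys two rules. It is zero from the moment that a path leaves~$S_\gamma$ by a lowering move. Otherwise, each successor that we do not explicitly prescribe is \emph{canonical}: when a twisted raising move is applied to a principal or remote functional~$f$, we take $y=0$ if $f|_X=0$, and otherwise some~$y$ with $D(f,y)\le1/2$. The trajectory itself is continued by the corresponding scalar multiple.

At each time we attempt at most one task, of one of the two kinds below. Unless~$t$ becomes a node, we set $P_t=\emptyset$, $h_t=h_{t-1}+1$, and $S_t=S_{t-1}^+$. Both kinds of task use Lemma~\ref{successors} at time $t-1$; that lemma is proved along with the recursion.

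\smallskip
\emph{A twist task} is a twist $(a,X,F,D)$ with $X\subseteq E_{t-1}$ and $F\subseteq Y_{t-1}$. It is performed if
\begin{equation}\label{admissible}
\text{for each }f\in W_{t-1}\text{ there is }y\in F\text{ with }D(f,y)\le1/2.
\end{equation}
Choose $C\ge1$ and $h\ge h_{t-1}$ such that:
\begin{itemize}
\item $h$ is as required before~\eqref{weights}, and it bounds the levels of all earlier twists and the weights in all principal functionals so far;
\item $a$ is a combination of products~\eqref{normal}, each with level sum at most~$h$, and the moduli of the coefficients have sum at most~$C$;
\item if $D(\phi,y)\le1$, then $D(\phi,0)\le C$, and $y/C$ is an absolutely convex combination of elements of~$W_{t-1}$ of rank at most~$h$.
\end{itemize}
Install the twist at a level $k>2h$ with $10C^2\epsilon_k\le1$, and extend the trajectories of all nodes by the two rules. The first rule is legitimate because $k>h$.

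\smallskip
\emph{A node task} is a triple $(i,\gamma,b)$, where $b\in B_{t-1}$, and~$\gamma$ is either absent or a node of index~$i$ and age less than~$n_i$. If~$\gamma$ is absent, the task is performed. Otherwise, it is performed if~$b$ is both
\begin{itemize}
\item \emph{late} for~$\gamma$: for each $w\in S_\gamma^+$, the functional $b\hw$ belongs to~$B_{t-1}$ and vanishes on~$E_\gamma$;
\item \emph{removable} for~$\gamma$: for each $x\in E_{t-1}$ with $\|x\|_{t-1}\le1$, there is $G\in\Phi_{t-1}$ such that $|10G(\hw)-b(\hw x)|\le2^{-\gamma}$ for all $w\in S_\gamma$.
\end{itemize}
Then~$t$ becomes a node with index~$i$, predecessor~$\gamma$, and $b_t=b$; note that $\Phi_t=\Phi_{t-1}$. By total boundedness, we can choose $P_t$, containing the empty word, and~$h_t$ so that, for each $G\in\Phi_t$, there is $c\in M_t\cap E_t$ with
\begin{equation}\label{net}
(a\mapsto d_t(ac))\in\Phi_t,\qquad|d_t(\hw c)-G(\hw)|\le2^{-t}/10\quad(w\in S_{t-1}).
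\end{equation}
Take a trajectory $(b^w)$ in~$B_{t-1}$ which starts at~$b$ and satisfies $b^w=b\hw$ on~$S_\gamma^+$. It exists by lateness and Lemma~\ref{successors}(ii), and it has cost zero when a move available at time~$\gamma$ is applied at a path in~$S_\gamma$. Set
\begin{equation}\label{node}
f_w=f_w^\gamma+\theta_ib^w+d_t\hw,
\end{equation}
omitting the first term if~$\gamma$ is absent.

This is a trajectory. Indeed, the finiteness conditions hold for each term, and the last term has cost zero. Suppose that a move~$g$ is applied at~$w$. If $w\in S_\gamma$ and~$g$ was available at time~$\gamma$, the cost is that of the first term. If $w\in S_\gamma$ and~$g$ became available later, the cost is at most $1/2+\theta_i$. In all other cases it is at most $1/100+\theta_i$.

Choose~$S_t$ to contain each~$w$ with $\lo f_w\le h_t$, and each path~$w$ of lowering moves with $f_w\ne0$. Set $f^t_w=f_w$ when~$w$ belongs to~$S_t$ or leaves it by its last move, and continue by the two rules.

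\smallskip
Canonical successors always exist. Indeed, \eqref{weights} and the choices of~$k$ and~$S_t$ show that
\begin{equation}\label{remote}
\text{a remote functional which does not belong to $W_s$ vanishes on $E_s$.}
\end{equation}
So if a canonical successor of~$f$ is required for a twist installed at time~$t$, then either $f|_X=0$ or~\eqref{admissible} applies. By~\eqref{weights}, the extended families are trajectories, and only finitely many remote functionals are non-zero on a given~$E_s$. Moreover, every remote functional vanishes on $M_t\cap E_t$ for every node~$t$: either it belongs to $W_{t-1}\subset Y_{t-1}$, or it vanishes on~$E_t$.

It remains to list the tasks. Fix a map $\pi\colon\N\to(\N\cup\{0\})\times\N$ which takes every value infinitely often. After each time $s\ge0$, we register countably many tasks, numbered $(s,1),(s,2),\ldots$. At time~$t$, we attempt task number~$\pi(t)$ if it has been registered. The tasks registered after time~$s$ are the following, where~$\gamma$ ranges over all eligible choices.
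\begin{itemize}
\item All \emph{rational} twists with $X\subseteq E_s$ and $F\subseteq Y_s$. This means that~$X$ and~$F$ are coordinate subspaces, $a$ is a polynomial in the $\ell_\alpha$ and $\partial_\alpha$ over $\mathbb{Q}(\sqrt{-1})$, and~$D$ is the maximum of the moduli of finitely many functionals with coefficients in this field.
\item For odd~$i$, the tasks $(i,\gamma,b)$, where~$b$ runs through a countable dense subset of those elements of~$B_s$ which are late for~$\gamma$ at time $s+1$. We require density within each finite-dimensional coordinate subspace.
\item For $i=2j$, the tasks $(i,\gamma,d_\lambda/3)$, where $\lambda\le s$ is a node created by task number~$\pi(j)$.
\end{itemize}
By~\eqref{node}, $d_\lambda\hw\in3B_\lambda$ for $w\in S_\lambda$. Hence $d_\lambda/3$ is late for every node $\gamma<\lambda$.

\begin{lemma}\label{successors}
At each time~$t$:
\begin{enumerate}
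\item each $f\in B_t$ has, under each available move, a successor in~$B_t$ at cost at most one;
\item each $f\in B_t$ is the starting point of a trajectory in~$B_t$;
\item $W_t$ spans~$Y_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). We may suppose that $f\in W_t$. The construction covers raising moves, and also lowering moves when~$f$ has rank zero. If~$f$ has positive rank, its last move expresses it as
\begin{equation}\label{last}
f=\beta f'\partial(u)\qquad\text{or}\qquad f=\beta\bigl(f'\partial(u^0)+\psi\partial(u^1)\bigr),\quad\psi=f'a+y.
\end{equation}
Here $f'\in W_t$, $D(f',y)\le1$, and~$\beta$ is at most $\beta(u)$ or~$100$, respectively.

Let~$B^r$ be the absolutely convex hull of the elements of~$W_t$ of rank at most~$r$. A raising link move of level~$k$ maps~$B^r$ into~$B^{r+k}$. We show by induction on~$r$ that each lowering link move~$\ell(v)$ preserves~$B^r$. In the first case of~\eqref{last}, $f\ell(v)=\beta(u\cdot v)f'$, and Lemma~\ref{vectors}(ii) applies. In the second, let~$k$ be the level of the twist, so that $f'\in B^{r-k}$. The induction hypothesis and the expansion of~$a$ give $\psi\in2CB^{r-k+h}\subseteq2CB^r$. Hence
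\[ f\ell(v)=\beta(u^0\cdot v)f'+\beta(u^1\cdot v)\psi\in(\tfrac12+2C\epsilon_k)B^r\subseteq B^r. \]

Now fix an installed twist. We know that $B_ta\subseteq CB_t$, and that $D(\,\cdot\,,0)\le C$ on~$B_t$ because raising successors exist. Consider its lowering moves, with vectors $v^0,v^1$. If the last move of~$f$ belongs to another twist, then zero is a successor at cost zero. In the other cases, $f\ell(v^1)\in B_t$ by the calculation just given. For the twisted move, in the first case of~\eqref{last} we take the successor
\[ \beta(u\cdot v^0)f'+\beta(u\cdot v^1)f'a\in(\tfrac12+C\epsilon_k)B_t, \]
whose cost is at most $C\epsilon_k$. In the second case we use the parameter $\beta(u^0\cdot v^1)y$ in~\eqref{down}. The cost is at most $1/2+2C^2\epsilon_k$, and the successor is
\[ \beta(u^0\cdot v^0)f'+\beta(u^1\cdot v^0+u^0\cdot v^1)\psi+\beta(u^1\cdot v^1)\psi a\in(\tfrac12+4C^2\epsilon_k)B_t. \]

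(ii). Use~(i) for the lowering moves, choosing the successor zero whenever the level exceeds the greatest weight. By~\eqref{weights}, only finitely many non-zero functionals arise. Express each as a finite absolutely convex combination of elements of~$W_t$, and follow the trajectories of their nodes for the raising moves.

(iii). By~(i), the span of~$W_t$ is $\mathscr{L}$-invariant. It contains~$Y_{t-1}$ and~$d_t$. For $\mu=\alpha_1\cdots\alpha_m\in P_t$, the functional $d_t\ell_{\alpha_1}\cdots\ell_{\alpha_m}$ equals~$e_\emptyset^*$ on the copy of~$\mathscr{F}$ indexed by~$\mu$, plus terms on copies indexed by longer words. Since $e_\emptyset^*\mathscr{L}$ contains every~$e_\nu^*$, downward induction on~$m$ completes the proof.
\end{proof}

Set $W=\bigcup_tW_t$, $B=\bigcup_tB_t$, and $\|x\|=\sup_{f\in W}|f(x)|$ for $x\in E_\infty$.

Consider a principal functional $f=f^\gamma_w$ of index~$i$. Follow the predecessors of~$\gamma$ for as long as their sets~$S$ contain~$w$. This gives the \emph{chain} $\gamma_1<\cdots<\gamma_p=\gamma$ of~$f$, where $p\le n_i$. Set $f_j=f^{\gamma_j}_w$. By~\eqref{node},
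\begin{equation}\label{chain}
f_1=\phi+d_{\gamma_1}\hw,\qquad f_j=f_{j-1}+\theta_ib_{\gamma_j}\hw+d_{\gamma_j}\hw\quad(j\ge2),
\end{equation}
where $\phi\in\frac1{10}B_{\gamma_1-1}$, and $b_{\gamma_j}\hw\in B_{\gamma_j-1}$ vanishes on~$E_{\gamma_{j-1}}$. Consequently, for $x\in E_s$,
\begin{equation}\label{evaluate}
f(x)=\begin{cases}\phi(x)&\text{if }s<\gamma_1,\\ f_j(x)+\theta_ib_{\gamma_{j+1}}(\hw x)&\text{if }\gamma_j\le s<\gamma_{j+1}.\end{cases}
\end{equation}
Together with~\eqref{remote}, this gives $\|x\|_t\le\|x\|_s+\|x\|_{t-1}/10$ for $t>s$, and so
\begin{equation}\label{norm}
\|x\|\le2\|x\|_s<\infty\qquad(x\in E_s).
\end{equation}
By Lemma~\ref{successors}(iii), $\|\cdot\|$ is a norm. We define~$E$ to be the completion of~$E_\infty$. All linear moves act contractively on~$E$, so $\mathscr{L}\subset\BE$. The sequence~$(d_t)$ is bounded and weak$^*$-null.

\begin{lemma}\label{dual}
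The subspace~$Y_\infty$ is norm-dense in~$E^*$.
\end{lemma}

\begin{proof}
We first show that each weak$^*$-limit~$f$ of a sequence in~$W$ is within $1/10$ of~$Y_\infty$. Distinct remote functionals tend to zero, so consider principal ones. If the first nodes of their chains tend to infinity, then $\|f\|\le1/10$ by~\eqref{evaluate}. Otherwise, pass to a subsequence along which the index and the length of the chain are constant and, for some~$j$, the functional~$f_j$ is constant while all subsequent nodes tend to infinity. Then $\|f-f_j\|\le\theta_i$.

If the lemma fails, there is a norm-one $g\in E^*$ at distance more than $1/2$ from~$Y_\infty$. So there are unit vectors~$x_n$ with $|g(x_n)|>1/2$ on which each element of~$Y_\infty$ eventually vanishes. Represent~$g$ by a measure of norm one on the weak$^*$-closure of~$W$. Fatou's lemma gives $\limsup|g(x_n)|\le1/10$, a contradiction.
\end{proof}

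\begin{lemma}\label{forms}
\begin{enumerate}
\item For $r\in\N$ and $\epsilon>0$, there is a finite set $A\subset Y_\infty$ with the following property. Whenever $f\in B$, $t\in\N$, and $x\in E_\infty$ has norm at most one and is annihilated by~$A$, there is $G\in\Phi_t$ with $|2G(\hw)-f(\hw x)|\le\epsilon$ for all $w\in S_r$.
\item For each node~$\gamma$, there are a finite-dimensional subspace $X_\gamma\subset E_\infty$ and $\eta>0$ such that each $b\in B$ with $\|b|_{X_\gamma}\|<\eta$ is removable for~$\gamma$ at all later times.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). The closures of the sets $\{(G(\hw))_{w\in S_r}:G\in\Phi_t\}$ for $t\ge r$ form a decreasing sequence of compact sets. Choose $s\ge r$ such that the $s^{\text{th}}$ set lies within $\epsilon/2$ of all the others. It now suffices to arrange that $|f(\hw x)|\le2$ for every path~$w$ available at time~$s$. We consider only such paths.

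Call $y\in Y_\infty$ \emph{good} if $\sup\beta(w)\|y\hw\|<\infty$, where~$w$ ranges over the paths of raising moves. We claim that every~$y$ is good. Starting from an element of~$W$, follow the trajectory of its node along~$w$. The result has norm $O(1/\beta(w))$, by the definition of the remote functionals. Only finitely many deviations in this process are non-zero, because they occur only at principal functionals or at functionals which are non-zero on~$E_s$. Hence the element is good if these deviations are.

A deviation from the twist at level~$k$ lies in $F\partial(u^1_\tau)$. Since~$F$ is spanned by functionals which precede that twist, the deviation is a combination of remote functionals with $\lo\ge k$. Their own deviations come only from twists of level greater than~$k$. There are finitely many twists at time~$s$, so the claim follows by downward induction on~$k$ and Lemma~\ref{successors}(iii). By~\eqref{weights}, $y\hw$ is non-zero for only finitely many paths of lowering moves, so $\beta(w)\|y\hw\|$ is in fact bounded over all paths.

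Now let $(f_w)$ be a trajectory in~$B$ starting at~$f$. Then $f_w-f\hw$ is a sum of terms $y\widehat{w'}$, at most one for each final segment~$w'$ of~$w$. The deviations~$y$ lie in a bounded subset of a finite-dimensional space which does not depend on~$f$. Only finitely many paths have $\beta(w')\le R$, so for a suitable finite~$A$ all the corresponding terms vanish at~$x$. The remaining terms are dominated by a geometric series with sum $O(1/R)$. For large~$R$, this gives $|f(\hw x)|\le2$.

(ii). Take~$A$ from~(i) for $r=\gamma$ and $\epsilon=2^{-\gamma}/10$. Choose a finite-dimensional $X'\subset E_\infty$ such that each $x\in E_\infty$ with $\|x\|\le2$ agrees on~$A$ with some $x'\in X'$ of norm at most~$3$. Let~$X_\gamma$ contain $\hw X'$ for all $w\in S_\gamma$. For small~$\eta$, we have $|b(\hw x')|\le2^{-\gamma-1}$. Now use~\eqref{norm}, and apply~(i) to $(x-x')/5$.
\end{proof}

\section{The operators on $E$ and the proof of Theorem~\ref{main}}
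\noindent
For $T\in\BE$, let $\|T\|_e$ be the infimum of the norms of the restrictions of~$T$ to the annihilators of the finite subsets of~$Y_\infty$. Our aim is to show that~$\mathscr{L}$ is dense in~$\BE$ for this seminorm. We begin by constructing a bounded subset of~$E^{**}$ on which to test operators.

\subsection*{Clean vectors}
For $r\in\N$, let~$Z_r$ consist of those $x\in E_\infty$ of norm at most one which are annihilated by the following finitely many functionals:
\begin{itemize}
\item the principal functionals in~$W_r$, and the remote functionals which are non-zero on~$E_r$;
\item the set~$A$ of Lemma~\ref{forms}(i) for~$r$ and $\epsilon=2^{-r}$;
\item a basis of a finite-dimensional space containing $f_w-f_\emptyset\hw$ for every trajectory and every $w\in S_r$.
\end{itemize}

Let $m\ge0$, $r_1<t_1<\cdots<r_m<t_m$, and $x_j\in Z_{r_j}\cap E_{t_j}$ be given. We recursively choose \emph{corrections} $c_t\in M_t\cap E_t$, and set
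\[ z_t=\sum_{t_j\le t}x_j+\sum_{s\le t}c_s\in E_t. \]
We take $c_t=0$ unless~$t$ is a node with a predecessor~$\gamma$. In that case, let~$i$ be its index, and take $c_t=c'+c''$ with $c',c''\in M_t\cap E_t$ as follows. The vector~$c'$ satisfies
\begin{equation}\label{c1}
|\theta_ib_t(\hw z_{t-1})+d_t(\hw c')|\le2^{-\gamma}\quad(w\in S_\gamma),\qquad|d_t(\hw c')|\le1\quad(w\in S_t),
\end{equation}
and is zero whenever zero will do. The vector~$c''$ is zero unless $r_j<\gamma\le t_j<t$ for some~$j$, in which case
\begin{equation}\label{c2}
|f^\gamma_w(x_j)+d_t(\hw c'')|\le2^{1-r_j}\quad(w\in S_{r_j}),\qquad|d_t(\hw c'')|\le2\quad(w\in S_t).
\end{equation}

\begin{lemma}\label{clean}
These choices can always be made, and $\|z_t\|_t\le20$ for each~$t$.
\end{lemma}

\begin{proof}
Suppose that this holds before time~$t$. Apply the removability of~$b_t$ to $z_{t-1}/20$, and then~\eqref{net}, to obtain a vector~$c$ for which $c'=-200\theta_ic$ satisfies~\eqref{c1}. For~\eqref{c2}, note that $f^\gamma_w(x_j)=f^\gamma_\emptyset(\hw x_j)$ for $w\in S_{r_j}$, and use Lemma~\ref{forms}(i) and~\eqref{net}.

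A remote functional vanishes on all corrections, and on all but at most one~$x_j$. Let $f=f^\gamma_w\in W_t$ be principal, with chain $\gamma_1<\cdots<\gamma_p$, and set $\alpha_l=f_l(z_{\gamma_l-1}+c_{\gamma_l})$. By~\eqref{chain}, $|\alpha_1|\le2+3$. For $l\ge2$, the difference $\alpha_l-\alpha_{l-1}$ is the first expression in~\eqref{c1}, plus the first expression in~\eqref{c2} if $r_j<\gamma_{l-1}\le t_j<\gamma_l$ for some~$j$.

The terms of the former kind contribute at most~$1$ in total. Those of the latter kind occur at most once for each~$j$, and those with $w\in S_{r_j}$ contribute at most~$2$. Any other has $w\in S_{t_j}\setminus S_{r_j}$. This determines~$j$, and the term is at most~$3$. Finally, $f(z_t)-\alpha_p$ is zero or $f(x_j)$ for the unique~$j$ with $r_j<\gamma\le t_j$. Thus $|f(z_t)|\le12$.
\end{proof}

By~\eqref{norm} and Lemma~\ref{dual}, $\|z_t\|\le40$ and $(z_t)$ converges weak$^*$ to some $z\in E^{**}$. We call~$z$, together with its data, \emph{clean}. If $r>t_m$ and $x\in Z_r$, then for large~$t$ we may append $(r,x,t)$ to the data while retaining the corrections up to time~$t$. The resulting clean vectors, which we say \emph{extend}~$z$, converge weak$^*$ to $z+x$ as $t\to\infty$.

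\begin{lemma}\label{support}
Let~$\Lambda$ be the set of nodes created by one numbered task, and suppose that it is infinite. Let~$z$ be a clean vector with $c_\lambda=0$ for all large $\lambda\in\Lambda$. Then $d_\lambda(Tz)\to0$ as $\lambda\to\infty$ in~$\Lambda$, for each $T\in\BE$.
\end{lemma}

\begin{proof}
There are arbitrarily large $i=2j$ for which~$\pi(j)$ is the number of the task. Fix one, and set $n=n_i$. Let $s_1<s_1'<\cdots<s_n<s_n'$, where~$s_1$ exceeds~$t_m$ and every $\lambda\in\Lambda$ with $c_\lambda\ne0$. Set $y_l=z_{s_l'}-z_{s_l}$. This is a sum of corrections, and $\|y_l\|\le80$. We claim that
\begin{equation}\label{upper}
\|y_1+\cdots+y_n\|\le260\,\theta_{i+1}n.
\end{equation}

For an interval $J\subseteq\{1,\ldots,n\}$, set $y_J=\sum_{l\in J}y_l$. Remote functionals vanish on~$y_J$. Let~$f$ be principal, of index~$i'$, with chain $\gamma_1<\cdots<\gamma_p$.

Suppose first that $i'<i$. At most $n_{i-1}$ of the intervals $(s_l,s_l']$ meet the chain. The other values of $l\in J$ with $s_l'<\gamma_p$ form at most $n_{i-1}$ intervals, on each of which~$f$ acts as a single functional of norm at most $1/10$, by~\eqref{chain}. The remaining~$y_l$ are annihilated by~$f$.

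Suppose next that $i'\ge i$. Let~$\gamma_*$ be the first node of the chain after~$s_1$; if there is none, then $f(y_J)=0$. On the vectors~$y_l$ with $s_l'<\gamma_*$, the functional~$f$ again acts as a single functional of norm at most $1/10$. At most one~$l$ has $s_l<\gamma_*\le s_l'$. For $\gamma_*\le\gamma_j\le s<\gamma_{j+1}$, \eqref{evaluate} and~\eqref{c1} give
\[ f(z_s)=f_j(z)+\theta_{i'}b_{\gamma_{j+1}}(\hw z_s),\qquad|f_{j+1}(z)-f_j(z)|\le2^{-\gamma_j}, \]
while $f(z_s)=f_p(z)$ for $s\ge\gamma_p$. If $i'>i$, the term involving~$b_{\gamma_{j+1}}$ is at most $40\theta_{i+1}$. If $i'=i$, it is zero: then $b_{\gamma_{j+1}}=d_\lambda/3$ with $\lambda\in\Lambda$, and lateness forces $\lambda>\gamma_j>s_1$, so that~$z_s$ has no component in~$M_\lambda$. Hence the indices $l\in J$ with $s_l\ge\gamma_*$ contribute at most $1+80\theta_{i+1}|J|$.

Combining the two cases, we obtain
\[ \|y_J\|\le81n_{i-1}+80\theta_{i+1}|J|+\frac1{10}\max\sum_{q}\|y_{J_q}\|, \]
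where the maximum is over all families of at most $n_{i-1}$ disjoint subintervals of~$J$. Induction on $e\ge0$ yields
\[ \|y_J\|\le90n_{i-1}^e+(90\theta_{i+1}+80\cdot10^{-e})|J|, \]
and $e=(i+2)^2$ gives~\eqref{upper}.

Assume that the lemma fails. After scaling~$T$, we have $\operatorname{Re}d_\lambda(Tz)>3$ for infinitely many $\lambda\in\Lambda$. We successively choose $s_l<\lambda_l<s_l'<\xi_l$, each very large in terms of all earlier choices. Here~$\lambda_l$ is one of those elements of~$\Lambda$, and~$\xi_l$ is a node created by the task $(i,\xi_{l-1},d_{\lambda_l}/3)$, with~$\xi_0$ absent. By Lemma~\ref{forms}(ii), this task is performed infinitely often when~$\lambda_l$ is large.

The sequence~$(d_t)$ is weak$^*$-null, and $z_s\to z$ weak$^*$. So we can arrange that $\operatorname{Re}d_{\lambda_l}(Ty_l)>3$, while all the numbers $d_{\xi_l}(Ty_{l'})$, and $d_{\lambda_l}(Ty_{l'})$ for $l\ne l'$, are as small as we please. Since $f^{\xi_n}_\emptyset=\sum_l(\theta_id_{\lambda_l}/3+d_{\xi_l})$, it follows that
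\[ \theta_in_i-1\le|f^{\xi_n}_\emptyset(Ty_1+\cdots+Ty_n)|\le260\,\theta_{i+1}n_i\|T\|. \]
This is false for large~$i$, because $\theta_in_i\to\infty$ and $\theta_{i+1}/\theta_i\to0$.
\end{proof}

\begin{proposition}\label{few}
For each $T\in\BE$, we have $\inf_{a\in\mathscr{L}}\|T-a\|_e=0$.
\end{proposition}

\begin{proof}
Assume the contrary, and scale~$T$ so that $\|T-a\|_e\ge4$ for all $a\in\mathscr{L}$. Fix an odd~$i$ with $\theta_in_i>40\|T\|$. For $1\le l\le n_i$, we shall find a clean vector~$z$ and a node $\gamma>t_m$ of index~$i$ and age~$l$ such that
\begin{equation}\label{induction}
\operatorname{Re}f^\gamma_\emptyset(Tz)>l\theta_i.
\end{equation}
For $l=n_i$, this contradicts $\|z\|\le40$. We describe the passage from~$l$ to $l+1$. The first step is the same, with $z=0$ and all conditions involving~$\gamma$ omitted.

Let~$\mathscr{R}$ be the span of~$T$ and $\{\hw:w\in S_\gamma\}$. Let~$\Omega$ be the set of functionals on~$\mathscr{R}$ of the form
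\[ \omega(R)=\lim_nf_n(Rx_n), \]
where $f_n\in W$, $x_n\in E_\infty$, $\|x_n\|\le1$, and each element of~$Y_\infty$ eventually vanishes on~$(x_n)$. Such a sequence is weakly null, and lies eventually in each~$Z_r$. The set~$\Omega$ is balanced, and $\sup_{\omega\in\Omega}|\omega(R)|\ge\|R\|_e$. By the Hahn--Banach and bipolar theorems, its closed convex hull contains a functional~$\omega_0$ with
\[ \omega_0(T)=4,\qquad\omega_0(\hw)=0\quad(w\in S_\gamma). \]

Fix $\omega\in\Omega$, with its sequences $(f_n)$ and $(x_n)$, and take trajectories $(f_{n,w})$ in~$B$ starting at~$f_n$. Let~$X'$ be the sum of~$X_\gamma$ and the spaces $\hw E_\gamma$ for $w\in S_\gamma^+$. The quantities
\[ f_{n,w}-f_n\hw\ \ (w\in S_\gamma^+),\qquad f_n|_{X'},\qquad(R\mapsto f_n(Rz))\in\mathscr{R}^* \]
are bounded in finite-dimensional spaces, so we may suppose that they converge. Take~$n'$ large and then~$n$ much larger. Subtracting from $(f_n-f_{n'})/3$ a small element of a fixed finite-dimensional subspace of~$Y_\infty$, we obtain a functional~$b$ which vanishes on~$X'$. For $w\in S_\gamma^+$, the functional $b\hw$ differs from $(f_{n,w}-f_{n',w})/3\in\frac23B$ by a small element of a fixed finite-dimensional space. Hence $b\hw\in B$, and~$b$ is late for~$\gamma$ at all large times.

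Moreover, $R\mapsto b(R(z+x_n))$ is as close as we please to $\omega/3$, and $z+x_n$ is as weak$^*$-close as we please to~$z$. Both statements remain true when $z+x_n$ is replaced by a suitable clean extension of~$z$ whose new time~$r$ exceeds~$\gamma$.

Approximate~$\omega_0$ by an average of finitely many elements of~$\Omega$, and apply this procedure to each of them in turn. At every step, choose the new clean vector close enough to the last to preserve all previous estimates, including~\eqref{induction}. Average the resulting functionals, and perturb the average slightly within the late functionals. We obtain a clean extension~$z'$ of~$z$ and a registered task $(i,\gamma,b)$ such that
\[ \operatorname{Re}f^\gamma_\emptyset(Tz')>l\theta_i,\qquad\operatorname{Re}b(Tz')>1,\qquad|b(\hw z')|<2^{-\gamma}\quad(w\in S_\gamma), \]
and~$b$ is removable for~$\gamma$ by Lemma~\ref{forms}(ii).

This task creates an infinite set~$\Lambda$ of nodes. For large $\lambda\in\Lambda$, the correction of~$z'$ at~$\lambda$ is zero. Indeed, $c'=0$ satisfies~\eqref{c1}, and $c''=0$ because~$\gamma$ lies in none of the intervals $(r_j,t_j]$. By Lemma~\ref{support}, $d_\lambda(Tz')\to0$ along~$\Lambda$. Since $f^\lambda_\emptyset=f^\gamma_\emptyset+\theta_ib+d_\lambda$, every sufficiently large $\lambda\in\Lambda$ satisfies $\operatorname{Re}f^\lambda_\emptyset(Tz')>(l+1)\theta_i$, as required.
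\end{proof}

\begin{proof}[Proof of Theorem~{\normalfont\ref{main}}]
The space~$E$ is non-zero, and~$E^*$ is separable by Lemma~\ref{dual}. Each~$\ell_\alpha$ is left-invertible but not surjective, so~$E$ is infinite-dimensional. Set
\[ \Delta_k=\frac1{N_k}\sum_{\alpha\in I_k}\partial_\alpha\otimes\ell_\alpha\in\BE\ptp\BE. \]
The link moves are contractions, so Lemma~\ref{vectors}(i) gives $\|\Delta_k-\Delta_{k+1}\|\le N_k^{-1/5}$. Hence $(\Delta_k)$ converges to some~$\Delta$, which the product map sends to the identity operator.

Let $T\in\BE$. By Proposition~\ref{few}, there are a rational $a\in\mathscr{L}$ and a finite-dimensional coordinate subspace $F\subset Y_\infty$ such that $K=T-a$ has norm at most $1/4$ on the annihilator of~$F$. Thus, for each~$f$ in the unit ball of~$E^*$, there is $y_f\in F$ with $\|fK-y_f\|\le1/4$. Choose unit vectors $x_1,\ldots,x_m\in E_\infty$ with $\max_j|y(x_j)|\ge\|y\|/2$ for $y\in F$, and vectors $x_j'\in E_\infty$ with $\|x_j'-Kx_j\|\le1/4$. Allowing $\|x_j\|\le1$, we can take all of them to have rational coordinates. Let~$X$ be a finite-dimensional coordinate subspace containing each~$x_j'$, and define a norm on $X^*\oplus F$ by
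\[ D(\phi,y)=\max\Bigl\{\max_j|\phi(x_j')-y(x_j)|,\ \eta|\phi|_\infty\Bigr\}. \]
Here $|\phi|_\infty$ is the largest modulus of a coordinate of~$\phi$, and $\eta>0$ is a small rational. For $\|f\|\le1$, we then have $D(f,y_f)\le1/2$. If also $D(f,y)\le1$, then $\|y-y_f\|\le3$, and so
\begin{equation}\label{robust}
\|fK-y\|\le4.
\end{equation}

The rational twist $(a,X,F,D)$ satisfies~\eqref{admissible} at all times, so it is installed at infinitely many levels~$k$. For such a level, consider the operators
\[ U_\tau=\partial(u^0_\tau)+T\partial(u^1_\tau),\qquad U'_\tau=\ell(v^0_\tau)+\ell(v^1_\tau)T. \]
Each $f\in W$ has successors~\eqref{up} and~\eqref{down} in~$B$ at cost at most one, say with parameters~$y$ and~$y'$. The functionals $fU_\tau$ and $fU'_\tau$ differ from them by
\[ (fK-y)\partial(u^1_\tau)\qquad\text{and}\qquad f\ell(v^1_\tau)K-y', \]
respectively. The linear moves $\partial(u^1_\tau)$ and $\ell(v^1_\tau)$ are contractions, so~\eqref{robust} implies that $\|U_\tau\|\le5$ and $\|U_\tau'\|\le5$. By Lemma~\ref{vectors}(i),
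\[ \Av\,U_\tau\otimes U'_\tau=\kappa(T\Delta_k-\Delta_kT). \]
Letting $k\to\infty$ through these levels, we obtain $\|T\Delta-\Delta T\|\le25/\kappa$. This bound holds for every $T\in\BE$, whatever its norm. Hence $T\Delta=\Delta T$, and~$\Delta$ is a diagonal.
\end{proof}

\begin{proof}[Proof of Corollary~{\normalfont\ref{cor}}]
Clause~(iii) and the strong splitting of singular, admissible extensions hold for every contractible Banach algebra; see \cite[Section~2.8]{dales}. For the remaining assertions, it suffices to show that each homomorphism~$\rho$ from~$\BE$ into a Banach algebra is continuous, since derivations are then continuous as well.

The Main Boundedness Theorem of Bade and Curtis (see \cite[Chapter~5]{dales}) states that $\|\rho(a_nb_n)\|=O(\|a_n\|\,\|b_n\|)$ whenever $a_mb_n=0$ for $m\ne n$. Take distinct letters~$\alpha_n$ and arbitrary operators~$T_n$, and set $a_n=T_n\partial_{\alpha_n}$ and $b_n=\ell_{\alpha_n}$. Then $\|\rho(T_n)\|=O(\|T_n\|\,\|\partial_{\alpha_n}\|\,\|\ell_{\alpha_n}\|)$ for every sequence~$(T_n)$, so~$\rho$ is bounded.
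\end{proof}

We end with the result which explains why control of the operators was needed. It shows that the bidimension of the algebra of operators on a Banach space is at least one whenever that algebra is non-separable.

\begin{proposition}\label{separable}
Every contractible Banach algebra is separable.
\end{proposition}

\begin{proof}
Given $\epsilon>0$, take a finite tensor $\Delta_0=\sum_ia_i\otimes b_i$ at distance less than~$\epsilon$ from a diagonal. For each~$g$ in the unit ball, write $g\Delta_0-\Delta_0g=\sum_{j\le m}c_j\otimes c_j'$, where $\sum\|c_j\|^2<2\epsilon$ and $\sum\|c_j'\|^2<2\epsilon$. The row $R_g=(ga_i,a_i,c_j)$ and the column $Q_g=(b_i,-b_ig,-c_j')$ satisfy $\sum_l(R_g)_l\otimes(Q_g)_l=0$. Hence there is a scalar orthogonal projection matrix~$P_g$ with $R_gP_g=R_g$ and $P_gQ_g=0$.

If~$g$ and~$g'$ have the same~$m$, and $P_g$ is sufficiently close to~$P_{g'}$, then
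\[ \|R_gQ_{g'}\|=\|R_g(P_g-P_{g'})Q_{g'}\|<\epsilon. \]
Expanding the left-hand side gives $\|g-g'\|<5\epsilon$. The closeness required depends only on $\epsilon$, $m$, and~$\Delta_0$. So the unit ball is a countable union of sets of diameter at most~$5\epsilon$.
\end{proof}

\end{document}
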